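\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\St}{\mathcal S}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}

\begin{document}
\title{Parabolic subgroups and irreducible boundary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a locally compact group, and let $\rho_\mu$ be its
quasi-regular representation on the Poisson boundary of a measure $\mu$.
Bader and Muchnik conjectured that $\rho_\mu$ is irreducible; this is
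known to fail for some measures.

We prove the conjecture for a generic measure, and for a generic
symmetric measure, on every countable group. A non-amenable group yields
uncountably many inequivalent irreducible representations in this way.

We also prove that, for a cocompact amenable subgroup $P$, the
representation $\rho_{G/P}$ is irreducible exactly when $P$ is maximal
amenable. For groups having such a subgroup, this gives the generic
conjecture and answers a question of Caprace, Kalantar and Monod.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the irreducibility of boundary representations.
Bader and Muchnik~\cite{BM} conjectured that the quasi-regular
representation on any boundary of a spread-out random walk is
irreducible. Bj\"orklund, Hartman and Oppelmayer~\cite{BHO} found
counterexamples. These leave the existence problem open: does every
countable group carry a random walk, with full support, whose Poisson
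boundary gives an irreducible representation? To our knowledge, this was
known only for special classes of groups; see Section~\ref{s:ex}.

The answer is yes. On every countable group a generic measure has this
property, and so does a generic symmetric measure
(Theorem~\ref{t:discrete}).

Our starting point is an idea of Bartholdi and Grigorchuk~\cite{BG}. They
study a branch group through the stabiliser $P$ of one boundary point,
which they call parabolic. They show that $P$ is weakly maximal and, for a
discrete group, equal to its commensurator, so that $\rho_{G/P}$ is
irreducible by Mackey's criterion. For a profinite group, whose boundary
is homogeneous, $\rho_{G/P}$ splits instead.

We apply this idea to the Furstenberg boundary of an arbitrary group. In
the discrete case $P$ may be trivial, and then Mackey's criterion fails.
It survives in approximate form: the characteristic function of $P$ is a
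limit of pure states defined by positive vectors (Theorem~\ref{t:mackey}).
We then reproduce these states inside Poisson boundaries.

In the homogeneous case, maximality decides the matter. If $P$ is
cocompact and amenable, then $\rho_{G/P}$ is irreducible if and only if
$P$ is maximal amenable (Theorem~\ref{t:cocompact}). Caprace, Kalantar and
Monod~\cite[\S6]{CKM} raised the question whether the stabiliser of a
generic point of the Furstenberg boundary always gives a simple
$C^*$-algebra $\rho_{G/P}(C^*(G))$. We obtain a positive answer for all
groups with a cocompact amenable subgroup, together with the generic
Bader--Muchnik conjecture for these groups (Theorem~\ref{t:poisson}).

We do not decide irreducibility for a prescribed measure. Nor do we treat
the non-discrete groups that have no cocompact amenable subgroup.

\section{Main definitions}

Groups are second countable and locally compact, subgroups are closed, and
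representations are unitary. A \emph{$G$-space} is a standard probability
space $(Y,\nu)$ on which $G$ acts, preserving the class of $\nu$. Its
\emph{quasi-regular representation} on $L^2(Y)$ is
\[
\rho_Y(g)v(y)=h(g,y)\,v(g^{-1}y),\qquad
h(g,y)=\Bigl(\frac{dg\nu}{d\nu}(y)\Bigr)^{1/2}.
\]
Homogeneous spaces, including $G$ itself, carry their invariant measure
class.

We regard $L^1(Y)$ as the space of real measures $m\ll\nu$, with the total
variation norm, and write $\D(Y)$ for the set of probability measures in
it. For $m\ge0$ put $\sqrt m=(dm/d\nu)^{1/2}$; then
$\rho_Y(g)\sqrt m=\sqrt{gm}$. For $m,m'\in\D(Y)$ one has
\begin{equation}\label{e:hell}
\|\sqrt m-\sqrt{m'}\|^2\le\|m-m'\|\le2\|\sqrt m-\sqrt{m'}\|.
\end{equation}
If $u,u'$ are non-negative functions with $u+u'\le1$, then
\begin{equation}\label{e:sep}
\langle\sqrt m,\sqrt{m'}\rangle\le\sqrt{1-m(u)}+\sqrt{1-m'(u')}.
\end{equation}
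To see this, split the integral with the weights $1-u$ and $u$, and apply
the Cauchy--Schwarz inequality to each part.

A \emph{state} is a positive definite function on $G$ with value $1$ at
the identity, or the corresponding functional on $C^*(G)$. It is
\emph{pure} if its cyclic representation is irreducible. Each
$m\in\D(Y)$ defines the state
\[\varphi_m(g)=\langle\rho_Y(g)\sqrt m,\sqrt m\rangle.\]
When $G$ is discrete, states carry the topology of pointwise convergence.

\begin{defn}
Let $\M$ be either $\D(G)$ or the set of symmetric measures in $\D(G)$;
all our statements hold for both choices. It is a complete metric space.
A measure is \emph{non-degenerate} if it is equivalent to Haar measure. A
property holds for \emph{generic} $\mu$ if it holds on a comeagre subset
of $\M$.
\end{defn}

The non-degenerate measures form a dense $G_\delta$ in $\M$. The
\emph{Poisson boundary} of such a measure $\mu$ is a $G$-space $(B,\nu)$
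with $\mu*\nu=\nu$, such that $u\mapsto(g\mapsto g\nu(u))$ is an
isomorphism of ordered Banach spaces from $L^\infty(B)$ onto the bounded
$\mu$-harmonic functions~\cite{F63,KV}. We write $\rho_\mu$ for $\rho_B$,
and record three facts.

\smallskip
(B1) \emph{The measures $f*\nu$, with $f\in\D(G)$, are dense in $\D(B)$.}
Otherwise the Hahn--Banach theorem would give $m\in\D(B)$ and
$u\in L^\infty(B)$ with
$m(u)>\sup_g g\nu(u)=\operatorname{ess\,sup}u$.

\smallskip
(B2) Let $G$ act continuously on a compact space $Z$, and choose a
probability measure $\bar\nu$ on $Z$ with $\mu*\bar\nu=\bar\nu$. The
functions $g\mapsto g\bar\nu(u)$, for $u\in C(Z)$, are harmonic. They
therefore define a unital positive equivariant map
$\Theta\colon C(Z)\to L^\infty(B)$. The map
$m\mapsto\bar m=m\circ\Theta$ is a positive equivariant contraction, which
preserves total mass and sends $f*\nu$ to $f*\bar\nu$.

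\smallskip
(B3) Let $\mu_0,\eta\in\M$ and $0<t<1$, and put
$\alpha=t\sum_{k\ge0}(1-t)^k\mu_0^{*k}$. Every probability measure $\nu$
with $\mu*\nu=\nu$ satisfies
\begin{equation}\label{e:res}
\|\nu-\alpha*\eta*\nu\|\le t^{-1}\|\mu-(1-t)\mu_0-t\eta\|.
\end{equation}
Indeed, $\nu=(1-t)\mu_0*\nu+t\eta*\nu+(\mu-(1-t)\mu_0-t\eta)*\nu$, and it
suffices to iterate this identity.

\section{Main examples}\label{s:ex}

The table below compares our results with the main known cases. A sign
$+$ means that the representation on the Poisson boundary is irreducible.
In the first five rows, the support of the measure is only required to
generate the group.

\begin{center}\small
\begin{tabular}{r|l|c|l|}
Groups & Measures & & \\ \hline
Amenable & some (trivial boundary) & $+$ & \cite{KV,Ro}\\
Connected semisimple & non-degenerate & $+$ & \cite{F63,Ko}\\
Lattices in simple Lie groups & discretised Brownian motion & $+$ & \cite{CS}\\
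Hyperbolic & symmetric, finite support & $+$ & \cite{BM,Ga}\\
Lamplighter, Baumslag--Solitar & some, of finite support & $-$ & \cite{BHO}\\
\hline
All countable groups & generic & $+$ & Th.~\ref{t:discrete}\\
With cocompact amenable subgroup & generic & $+$ & Th.~\ref{t:poisson}\\
\hline
\end{tabular}
\end{center}

The last two rows are the contribution of this paper. The last one covers
connected groups, reductive groups over local fields, closed groups of
automorphisms of a locally finite tree that are transitive on its ends,
and, by a theorem of Monod~\cite{Mo}, all Gelfand pairs. For semisimple
Lie groups, the irreducibility in Theorem~\ref{t:cocompact} is a special
case of Kostant's theorem~\cite{Ko}; our proof uses no structure theory.

The device of perturbing a measure by a rare step, chosen afterwards,
comes from Kaimanovich--Vershik~\cite{KV} and Rosenblatt~\cite{Ro}.
Hartman and Kalantar~\cite{HK} combined it with the Furstenberg boundary,
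and Lemma~\ref{l:contract} is in their spirit. Alpeev~\cite{Al}
characterised $C^*$-simplicity through the Poisson boundary of a generic
measure. The projective action on positive measures used in
Theorem~\ref{t:cocompact} goes back to Furstenberg~\cite{F65}. Wendt and
Yamashita~\cite{WY} compare the Poisson and Furstenberg boundaries of a
product of a compact and an amenable subgroup, which is close to the first
half of the proof of Theorem~\ref{t:poisson}.

\section{Parabolic subgroups}

Let $\partial G$ be the \emph{Furstenberg boundary} of $G$, the universal
minimal strongly proximal compact space on which $G$ acts~\cite{F73}.
Fix $x\in\partial G$. We call its stabiliser $P$ a \emph{parabolic
subgroup}. The following properties will be used.

\begin{itemize}
\item The closure of the $G$-orbit of any probability measure on
$\partial G$ contains every Dirac mass.
\item If $G$ is discrete, then $P$ is amenable, $\partial G$ has a basis
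of clopen sets, and the fixed set of each $g\in G$ is
open~\cite[\S\S2--3]{BKKO}. If moreover $G$ is non-amenable, then
$\partial G$ has no isolated point: otherwise it would be finite by
minimality, hence a single point, and $G=P$.
\item If $G$ has a cocompact amenable subgroup, then $\partial G=G/P$ and
$P$ is amenable; see~\cite[Proposition~6.4]{CKM} and the Proposition
in~\cite{Mo}. In this case $P$ is \emph{maximal amenable}. Indeed, an
amenable subgroup $Q\ge P$ preserves a probability measure on $Q/P$. The
$G$-orbit of this measure is compact, so it is a Dirac mass, and $Q=P$.
\end{itemize}

\begin{lem}\label{l:contract}
Let $U\subset\partial G$ be open and non-empty, and let $\e>0$. There is
$\eta\in\D(G)$ such that $(\eta*\theta)(U)>1-\e$ for every probability
measure $\theta$ on $\partial G$.
\end{lem}

\begin{proof}
Choose a continuous function $u$ with $0\le u\le1_U$ and $\max u=1$. The
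functions $u_\eta(y)=\int u(gy)\,d\eta(g)$, for $\eta\in\D(G)$, form a
convex subset of $C(\partial G)$. It suffices to show that one of them is
everywhere greater than $1-\e$. If none is, the Hahn--Banach theorem gives
a probability measure $\theta$ with $\theta(u_\eta)\le1-\e$ for all
$\eta$. Then $g\theta(u)\le1-\e$ for all $g$, against the first property
above.
\end{proof}

\section{Quasi-regular representations}

\subsection{Discrete groups}
Suppose that $G$ is discrete. The characteristic function $1_P$ is the
state of the vector $\delta_x\in\ell^2(G/P)$. Mackey's criterion says that
it is pure exactly when $P$ equals its commensurator. Let $\N$ be the
closure of $\{\varphi_m:m\in\D(G/P)\}$; it is invariant under conjugation.

\begin{thm}\label{t:mackey}
There are an irreducible representation $\pi$ of $G$ and a unit vector
$\zeta$ with the following properties.
\begin{enumerate}
\item The pure states
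$\psi_z(g)=\langle\pi(gz)\zeta,\pi(z)\zeta\rangle$, for $z\in G$, belong
to $\N$, and every neighbourhood $W$ of $1_P$ contains one of them.
\item If $G$ is non-amenable, then for every such $W$, every finite
$F\subset G$ and every $\e>0$, there are $z,z'$ with
$\psi_z,\psi_{z'}\in W$ and
$|\langle\pi(gz)\zeta,\pi(z')\zeta\rangle|<\e$ for all $g\in F$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\rho=\rho_{G/P}$, and let $\St$ be the state space of
$\rho(C^*(G))$. It is the closed convex hull of the vector states of
$\rho$. Since
$|\langle\rho(g)v,v\rangle|\le\langle\rho(g)|v|,|v|\rangle$, compactness
shows that each $\psi\in\St$ satisfies $|\psi|\le\psi'$ pointwise for some
$\psi'$ in the closed convex hull of $\N$.

Enumerate $G=\{g_1,g_2,\dots\}$. Let $\St_0$ be the set of $\psi\in\St$
equal to $1$ on $P$; it contains $1_P$. Let $\St_n$ be the subset of
$\St_{n-1}$ on which $\Rea\psi(g_n)$ is maximal. These are closed faces of
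$\St$. Their intersection $\St_\infty$ is a non-empty face, all of whose
elements have the same real part.

Take $\psi\in\St_\infty$, and $\psi'\ge|\psi|$ as above. Then
$\psi'\in\St_0$. By induction on $n$, we get $\psi'\in\St_n$ and
$\psi'(g_n)=\Rea\psi(g_n)$. Hence $|\psi|\le\Rea\psi$, that is,
$\psi=\psi'$. So $\St_\infty$ is a single point $\psi$, which is therefore
a pure state. It is also extreme in the closed convex hull of $\N$, so
$\psi\in\N$ by Milman's theorem. Let $(\pi,\zeta)$ be its cyclic
representation. All the $\psi_z$ are pure and lie in $\N$.

Write $\psi=\lim\varphi_{m_i}$, and view the $m_i$ as measures on the
orbit $Gx\subset\partial G$. Along a subnet they converge to a probability
measure $\theta$. For disjoint clopen sets $V,V'$ and all $z,z'\in G$,
inequality~\eqref{e:sep} gives in the limit
\begin{equation}\label{e:far}
0\le\langle\pi(z)\zeta,\pi(z')\zeta\rangle
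\le\sqrt{1-z\theta(V)}+\sqrt{1-z'\theta(V')}.
\end{equation}

Enlarging $F$ and reducing $\e$, we may assume that $W$ contains every
state that is within $\e$ of $1_P$ on $F$. Choose a clopen neighbourhood
$U$ of $x$ which is fixed pointwise by $F\cap P$, and which is disjoint
from $gU$ for all $g\in F\setminus P$. For a non-empty clopen set
$V\subset U$, call $z$ \emph{adapted} to $V$ if $zx\in V$ and
$z\theta(V)>1-\e^2/4$. Such elements exist, because
$(\theta+\delta_x)/2$ can be contracted to a point of $V$.

Let $z$ be adapted to $V$. If $g\in F\cap P$, then $g$ fixes $zx$, so
$z^{-1}gz\in P$ and $\psi_z(g)=1$. If $g\in F\setminus P$, then
$0\le\psi_z(g)<\e$, by~\eqref{e:far} applied to $gz,gV$ and $z,V$. Thus
$\psi_z\in W$, which proves~(1).

If $G$ is non-amenable, then $U\setminus Fx$ is non-empty. Hence there are
non-empty clopen sets $V,V'\subset U$ with $FV\cap V'=\emptyset$. Elements
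$z,z'$ adapted to them satisfy~(2), again by~\eqref{e:far}.
\end{proof}

\subsection{Cocompact subgroups}
We turn to the homogeneous case, where no approximation is needed.

\begin{thm}\label{t:cocompact}
Let $P$ be any cocompact amenable subgroup of $G$. Then $\rho_{G/P}$ is
irreducible if and only if $P$ is maximal amenable.
\end{thm}

We use two standard facts on homogeneous spaces, both consequences of
Weil's formula~\cite[Appendix~B]{BHV}. First, $G/P$ has a quasi-invariant
measure with a continuous positive cocycle $h$. For any such measure, the
restriction of $h^2$ to $P\times\{P\}$ is the ratio of the modular
functions of $G$ and $P$. Second, when $G/P$ is compact and $f\in C_c(G)$,
the operator $\rho_{G/P}(f)$ has a continuous kernel. If $f\ge0$, this
kernel is non-negative, and it is positive at $(aP,bP)$ whenever
$f(ab^{-1})>0$.

\begin{proof}
Suppose that $P$ is properly contained in an amenable subgroup $Q$. The
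compact space $Q/P$ has an invariant probability measure, so the constants
form a proper subrepresentation of $\rho_{Q/P}$. By induction in stages,
$\rho_{G/P}$ is reducible.

Suppose now that $P$ is maximal amenable. Put $X=G/P$ and $\rho=\rho_X$.

\smallskip
\emph{Step 1: a positive eigenvector.}
Choose symmetric probability measures $\mu_n$ with densities in $C_c(G)$,
such that at each point of $G$ some density is positive. Let
$\mu=\sum c_n\mu_n$, where the weights $c_n>0$ have sum $1$ and decrease
so fast that the kernels of the operators $c_n\rho(\mu_n)$ have summable
supremum norms. Then $\rho(\mu)$ is self-adjoint and has a continuous,
strictly positive kernel. By the Perron--Frobenius theorem,
$r=\|\rho(\mu)\|$ is a simple eigenvalue, with a continuous, strictly
positive unit eigenvector $u$. Replacing the measure $\nu$ on $X$ by
$u^2\nu$, we may assume that $u=1$. Since the series converges uniformly,
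\begin{equation}\label{e:eigen}
\int_G h(g,y)\,d\mu(g)=r\qquad\text{for every }y\in X.
\end{equation}

Let $H$ be the closed span of $\rho(G)1$. An operator commuting with
$\rho(G)$ preserves the eigenline $\C1$, and so is scalar on $H$. It
remains to prove that $H^\perp=0$. Smoothing by $C_c(G)$ shows that
$H^\perp\cap C(X)$ is dense in $H^\perp$. Let $\K$ be the compact set of
probability measures on $X$ that annihilate $H^\perp\cap C(X)$; it
contains $\nu$. The group $G$ acts continuously on $\K$ by
\[
(g^{-1}\!\cdot\theta)(v)=\frac{\theta(\rho(g)v)}{k(g,\theta)},\qquad
k(g,\theta)=\theta(\rho(g)1)=\int_Xh(g,y)\,d\theta(y).
\]
Both $h$ and $k$ satisfy the cocycle identity
$c(gg',\cdot)=c(g,\cdot)\,c(g',g^{-1}\cdot)$. By~\eqref{e:eigen}, we have
$\int k(g,\theta)\,d\mu(g)=r$ for every $\theta$.

\smallskip
\emph{Step 2: for each $y\in X$ there is $\theta\in\K$ with
$k(\cdot,\theta)=h(\cdot,y)$.}
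Since $P$ is amenable, it preserves a probability measure $\kappa$ on
$\K$. Put $\kappa_{aP}=a\kappa$, and let
$\tilde\nu=\int\delta_y\otimes\kappa_y\,d\nu(y)$, a measure on
$X\times\K$. For the diagonal action,
$dg\tilde\nu/d\tilde\nu\,(y,\theta)=h(g,y)^2$. As $\mu$ is symmetric, it
follows that the measure
\[d\Lambda=h(g,y)\,d\mu(g)\,d\tilde\nu(y,\theta)\]
is invariant under the involution
$(g,y,\theta)\mapsto(g^{-1},g^{-1}y,g^{-1}\!\cdot\theta)$. By the cocycle
identity, this involution exchanges $w=k(g,\theta)/h(g,y)$ and $1/w$. Now
$\int1\,d\Lambda=\int w\,d\Lambda=r$, so
\[\int\bigl(w+w^{-1}-2\bigr)\,d\Lambda=0.\]
Hence $w=1$ almost everywhere. For some pair $(y,\theta)$ we therefore
have $k(g,\theta)=h(g,y)$ for $\mu$-almost all $g$, and then for all $g$
by continuity. By the cocycle identity, the set of $y$ that belong to such
a pair is $G$-invariant. It is thus all of $X$.

\smallskip
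\emph{Step 3: the map $y\mapsto h(\cdot,y)$ is injective.}
By the cocycle identity, its fibres define a closed $G$-invariant
equivalence relation. They are therefore the fibres of $G/P\to G/Q$, for
some subgroup $Q\ge P$. The cocycle $h$ descends to $G/Q$, where it is the
cocycle of the image of $\nu$. Comparing its values at the two base
points, we find that the modular functions of $P$ and $Q$ agree on $P$.
So the compact space $Q/P$ has an invariant probability measure. As $P$ is
amenable, so is $Q$; and $Q=P$ by maximality.

\smallskip
\emph{Step 4: conclusion.}
By Step 3, $X$ embeds as a compact subset of $\R^G$. Its closed convex
hull has an extreme point, which is of the form $h(\cdot,y)$ by Milman's
theorem. The measure $\theta\in\K$ given by Step 2 has this extreme point
as its barycentre, so $\theta=\delta_y$. Every function in
$H^\perp\cap C(X)$ therefore vanishes at $y$. This space is invariant and
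$G$ is transitive on $X$, so $H^\perp=0$.
\end{proof}

\section{Poisson boundaries}

\subsection{Discrete groups}
Let $G$ be discrete, and let $P$ again be parabolic. The first lemma says
that, near the state $1_P$, taking the square root of a convolution is
almost a linear operation.

\begin{lem}\label{l:linear}
Let $f\in\D(G)$ and $\e>0$. There are $b\in\R G$ and an open neighbourhood
$W$ of $1_P$ such that
\[\bigl\|\sqrt{f*m}-\rho_Y(b)\sqrt m\bigr\|<\e\]
for every $G$-space $Y$ and every $m\in\D(Y)$ with $\varphi_m\in W$.
\end{lem}

\begin{proof}
By~\eqref{e:hell} we may assume that $f$ has finite support. Let
$t_1P,\dots,t_sP$ be the cosets meeting this support. Put $c_i=f(t_iP)$,
$b=\sum\sqrt{c_i}\,t_i$ and $m'=\sum c_i\,t_im$. For a finite set
$F\subset P$ depending only on $f$ and the $t_i$, we have
\[
\|f*m-m'\|\le\max_{p\in F}\|pm-m\|\le\max_{p\in F}2\sqrt{2-2\varphi_m(p)}.
\]
Moreover $0\le\sqrt{m'}\le\rho_Y(b)\sqrt m$ pointwise, whence
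\[
\bigl\|\rho_Y(b)\sqrt m-\sqrt{m'}\bigr\|^2
\le\bigl\|\rho_Y(b)\sqrt m\bigr\|^2-1
=\sum_{i\ne j}\sqrt{c_ic_j}\,\varphi_m(t_j^{-1}t_i).
\]
Both bounds tend to $0$ as $\varphi_m\to1_P$. We conclude
by~\eqref{e:hell}.
\end{proof}

The second lemma says that a single step can impose a state of $\N$,
whatever the random walk does afterwards.

\begin{lem}\label{l:stable}
Let $W$ be a neighbourhood of $\psi\in\N$. There is a symmetric
$\eta\in\D(G)$ such that $\varphi_{\eta*m}\in W$, for the Poisson boundary
$B$ of every non-degenerate measure and for every $m\in\D(B)$.
\end{lem}

\begin{proof}
Let $\check\eta$ be the image of $\eta$ under inversion. If $\eta$ has the
required property, so does the symmetric measure $\eta*\check\eta$. We may
therefore ignore symmetry.

Take first $\psi=1_P$. Let $F\subset G$ be finite and let $\e>0$. Since
$P$ is amenable, there is a finitely supported probability measure $\beta$
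on $P$ with $\|g\beta-\beta\|<\e$ for $g\in F\cap P$. Let $U$ be a clopen
neighbourhood of $x$, fixed pointwise by the support of $\beta$ and
disjoint from $gU$ for $g\in F\setminus P$. Let $\eta'$ be given by
Lemma~\ref{l:contract} for $U$ and $\e$. Put $\eta=\beta*\eta'$ and
$m'=\eta*m$.

For $g\in F\cap P$ we have $2-2\varphi_{m'}(g)\le\|gm'-m'\|<\e$. Next,
apply (B2) to $Z=\partial G$, and put $u=\Theta(1_U)$. Then
$m'(u)=(\eta*\bar m)(U)>1-\e$. For $g\in F\setminus P$ we have
$u+gu\le1$, so $0\le\varphi_{m'}(g)\le2\sqrt\e$ by~\eqref{e:sep}. This
settles the case $\psi=1_P$.

In general, we may assume that $W$ is open, and then that
$\psi=\varphi_{f*\delta_x}$ for some $f\in\D(G)$. Apply
Lemma~\ref{l:linear} to $f$ and $\e$. If $\varphi_{m'}$ is close to $1_P$,
then
\[
|\varphi_{f*m'}(g)-\varphi_{m'}(b^*gb)|\le\e(2+\e)\qquad
\text{for all }g\in G.
\]
This holds in particular for $m'=\delta_x$ on $G/P$, whose state is $1_P$.
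So, for $\e$ small, $\varphi_{f*m'}\in W$ as soon as $\varphi_{m'}$ lies
in a suitable neighbourhood of $1_P$. If $\eta$ is given by the first case
for that neighbourhood, then $f*\eta$ has the required property.
\end{proof}

\begin{prop}\label{p:model}
Let $\mu_0\in\M$, $0<t<1$, $0<\e<1$ and $f_1,\dots,f_n\in\D(G)$. There are
$b_1,\dots,b_n\in\R G$ and an open neighbourhood $W$ of $1_P$ such that
every $\psi\in\N\cap W$ has the following properties.
\begin{enumerate}
\item $|\psi(b_l^*b_l)^{1/2}-1|\le\e$ for all $l$.
\item For every neighbourhood $W'$ of $\psi$, there is a non-empty open
set $O\subset\M$, within distance $3t$ of $\mu_0$, such that for each
non-degenerate $\mu\in O$ some unit vector $\xi\in L^2(B)$ has its state
in $W'$ and satisfies
\[\bigl\|\sqrt{f_l*\nu}-\rho_\mu(b_l)\xi\bigr\|<\e
\qquad\text{for all }l.\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\alpha$ be as in (B3). Apply Lemma~\ref{l:linear} to each
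$f_l*\alpha$, with error $\e/2$. This gives the $b_l$ and a common
neighbourhood $W$. Assertion~(1) follows, because $\psi$ is a limit of
states $\varphi_m\in W$.

For~(2), let $\eta$ be given by Lemma~\ref{l:stable} for $W\cap W'$. Let
$O$ be the open ball of radius $t\e^2/4$ around $(1-t)\mu_0+t\eta$, and
put $\xi=\sqrt{\eta*\nu}$. The state of $\xi$ lies in $W\cap W'$, so
$\rho_\mu(b_l)\xi$ is within $\e/2$ of $\sqrt{f_l*\alpha*\eta*\nu}$.
By~\eqref{e:res} and~\eqref{e:hell}, the latter vector is within $\e/2$ of
$\sqrt{f_l*\nu}$.
\end{proof}

\begin{thm}\label{t:discrete}
Let $G$ be a countable discrete group. Then $\rho_\mu$ is irreducible for
generic $\mu$. If $G$ is non-amenable, then for each irreducible
representation $\sigma$ the set of $\mu$ with $\rho_\mu\cong\sigma$ is
meagre.
\end{thm}

\begin{proof}
Fix a dense sequence $(f_l)$ in $\D(G)$. For non-degenerate $\mu$, put
$v_l=\sqrt{f_l*\nu}$. By (B1) and~\eqref{e:hell}, these unit vectors span
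a dense subspace of $L^2(B)$. Consider the following condition.
\begin{itemize}
\item[$(C_n)$] For all $i,j\le n$ there is $a\in\C G$, of norm at most $2$
in $C^*(G)$, such that
$\|\rho_\mu(a)v_l-\langle v_l,v_j\rangle v_i\|<1/n$ for all $l\le n$.
\end{itemize}
If $(C_n)$ holds for all $n$, then each operator
$v\mapsto\langle v,v_j\rangle v_i$ lies in $\rho_\mu(G)''$, and $\rho_\mu$
is irreducible. So it suffices to show that every ball in $\M$ contains a
non-empty open set whose non-degenerate elements satisfy $(C_n)$.

Given $\mu_0$ and $t$, apply Proposition~\ref{p:model} with $\e=1/(8n)$.
By Theorem~\ref{t:mackey}, there is a pure state $\psi_z\in\N\cap W$. The
vectors $w_l=\pi(b_lz)\zeta$ have norm at most $1+\e$, so the operators
$w\mapsto\langle w,w_j\rangle w_i$ have norm less than $2$. As $\pi$ is
irreducible, Kaplansky's density theorem gives $a_{ij}\in\C G$, of norm at
most $2$ in $C^*(G)$, with
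\begin{equation}\label{e:kap}
\|\pi(a_{ij})w_l-\langle w_l,w_j\rangle w_i\|<\e\qquad(i,j,l\le n).
\end{equation}

The left-hand sides are continuous functions of finitely many values of
$\psi_z$. Hence there is a neighbourhood $W'$ of $\psi_z$ such
that~\eqref{e:kap} remains true when $(\pi,\pi(z)\zeta)$ is replaced by
any representation and unit vector with state in $W'$. Let $O$ be the
corresponding open set. For non-degenerate $\mu\in O$, the
inequalities~\eqref{e:kap} hold for $\rho_\mu$ and the vectors
$\rho_\mu(b_l)\xi$, which are within $\e$ of the $v_l$. Therefore
\[
\|\rho_\mu(a_{ij})v_l-\langle v_l,v_j\rangle v_i\|
<\e+2\e+\bigl((1+\e)^3-1\bigr)<8\e=1/n.
\]
This proves the first assertion.

Now let $G$ be non-amenable, and suppose that $\rho_\mu\cong\sigma$ for a
non-meagre set of $\mu$. The vector states of $\sigma$ form a
norm-separable subset of $C^*(G)^*$. So there is a non-meagre set $Z$ of
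non-degenerate measures whose states $\varphi_\nu$ are pairwise at norm
distance at most $1/2$. This set is dense in some ball, with centre
$\mu_0$ and radius $4t<1$.

Apply Proposition~\ref{p:model} with $n=1$, $f_1=\delta_1$ and
$\e=1/100$. By Theorem~\ref{t:mackey}(2), applied to the support of
$b_1^*b_1$, we can choose $\psi_z,\psi_{z'}\in W$ so that the vectors
$w=\pi(b_1z)\zeta$ and $w'=\pi(b_1z')\zeta$ satisfy
$|\langle w,w'\rangle|<\e$. Their norms are within $\e$ of $1$.
Approximating the projection onto $\C w$ by Kaplansky's theorem, we find
$a\in\C G$, of norm at most $1$, with
\[|\psi_z(b_1^*ab_1)|>0.9,\qquad|\psi_{z'}(b_1^*ab_1)|<0.01.\]
These are open conditions on the two states. The proposition thus gives
two non-empty open subsets of the ball, on whose non-degenerate elements
$|\varphi_\nu(a)|>0.8$ and $|\varphi_\nu(a)|<0.1$ respectively. Both meet
$Z$, a contradiction.
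\end{proof}

\begin{cor}
Every countable group has a symmetric measure of full support whose
Poisson boundary gives an irreducible representation. If the group is
non-amenable, such measures give uncountably many pairwise inequivalent
irreducible representations.
\end{cor}

\subsection{Groups with a cocompact amenable subgroup}
Here, by contrast, a single representation is generic.

\begin{thm}\label{t:poisson}
Suppose that $G$ has a cocompact amenable subgroup, and let $P$ be
parabolic. For generic $\mu$, the representation $\rho_\mu$ is equivalent
to $\rho_{G/P}$, and is therefore irreducible.
\end{thm}

\begin{proof}
Apply (B2) to $Z=\partial G=G/P$. By (B1), the contraction
$m\mapsto\bar m$ maps $L^1(B)$ into $L^1(G/P)$. We show that it is
generically isometric. Note that for $f\in L^1(G)$, the map
$y\mapsto f*\delta_y$ is norm-continuous on $G/P$.

Fix $f\in L^1(G)$ with $\|f\|\le1$, and fix $\e,t\in(0,1)$ and
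$\mu_0\in\M$. Put $f'=f*\alpha$, with $\alpha$ as in (B3). There is a
finitely supported probability measure $\beta$ on $P$ with
\[\|f'*\beta\|<\|f'*\delta_x\|+\e.\]
This is the Glicksberg--Reiter theorem, whose proof is short. Let $d$ be
the infimum of $\|f'*\beta\|$. By the Hahn--Banach theorem, the set of $u$
in the unit ball of $L^\infty(G)$ with $(f'*\delta_p)(u)\ge d$ for all
$p\in P$ is non-empty. It is convex, weak-$*$ compact and invariant under
right translation by $P$. By amenability it contains a function on $G/P$,
so $d\le\|f'*\delta_x\|$.

Choose a neighbourhood $U$ of $x$ on which
$\|f'*\beta*\delta_y-f'*\delta_x\|<\e$. Let $\eta'$ be given by
Lemma~\ref{l:contract} for $U$ and $\e$. Put $\eta_1=\beta*\eta'$ and
$\eta=\eta_1*\check\eta_1$. Let $\mu$ be non-degenerate and within $t\e$
of $(1-t)\mu_0+t\eta$. Applying~\eqref{e:res} to $\nu$ and to $\bar\nu$,
we get
\begin{align*}
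\|f*\nu\|&\le\|f'*\beta\|+\e\le\|f'*\delta_x\|+2\e,\\
\|f*\bar\nu\|&\ge\|f'*\eta*\bar\nu\|-\e\ge\|f'*\delta_x\|-4\e.
\end{align*}
Thus $\|f*\nu\|\le\|f*\bar\nu\|+6\e$ for the non-degenerate measures in a
dense open subset of $\M$. Let $f$ run through a countable dense subset of
the unit ball, and let $\e\to0$. It follows that $m\mapsto\bar m$ is
isometric for generic $\mu$.

Its range is then closed, and contains $f*g\bar\nu$ for all $f\in L^1(G)$
and $g\in G$. Contracting $\bar\nu$ to $\delta_x$, we see that the range
contains $L^1(G)*\delta_x=L^1(G/P)$. A surjective isometry of $L^1$-spaces
that preserves total mass is a lattice isomorphism. It therefore preserves
$\langle\sqrt m,\sqrt{m'}\rangle$, which is the mass of
$\inf_{s>0}(sm+s^{-1}m')/2$. Hence $\sqrt m\mapsto\sqrt{\bar m}$ extends
to a unitary equivalence between $\rho_\mu$ and $\rho_{G/P}$. The latter
is irreducible by Theorem~\ref{t:cocompact}, since $P$ is maximal
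amenable.
\end{proof}

\section{Hecke algebras and spherical functions}

For a compact open subgroup $K$, the \emph{Hecke algebra}
$\mathcal H(G,K)$ is the convolution algebra of compactly supported
$K$-biinvariant functions on $G$. As in~\cite{BG}, a count of orbits on
the boundary gives information on this algebra.

\begin{cor}
Suppose that $G$ has a cocompact amenable subgroup, and let $P$ be
parabolic.
\begin{enumerate}
\item $\rho_{G/P}(C^*(G))$ is the algebra of all compact operators on
$L^2(G/P)$. In particular, it is simple.
\item If a compact open subgroup $K$ has $d$ orbits on $\partial G$, then
$\mathcal H(G,K)$ maps onto the matrix algebra $M_d(\C)$.
\end{enumerate}
\end{cor}

\begin{proof}
The operators $\rho_{G/P}(f)$, for $f\in C_c(G)$, have continuous kernels
and so are compact. An irreducible $C^*$-algebra of compact operators
contains them all, which proves~(1). The orbits of $K$ on the compact
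space $G/P$ are open, so $d$ is finite and is the dimension of the space
of $K$-fixed vectors. Compressing~(1) to this space proves~(2).
\end{proof}

Finally, let $(G,K)$ be a Gelfand pair, with $K$ compact. Monod~\cite{Mo}
showed that $G=KP$, and attached to the pair an analogue of
Harish-Chandra's spherical function, namely the state of the $K$-fixed
unit vector of $\rho_{G/P}$. By Theorem~\ref{t:cocompact} this vector is
cyclic. So for every Gelfand pair, as for semisimple groups, the
irreducible representation defined by this spherical function is the whole
of $L^2(\partial G)$.

\end{document}
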